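\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{condition}[theo]{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\title{Bounded Quasi-periodic Free Falls in the Spatial $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A free fall is a solution of the Newtonian $N$-body problem whose initial velocities all vanish. Periodic free falls are known, but in numerical experiments a system released from rest typically breaks up, and one may ask whether this happens almost surely. We show that it need not. For every $N\ge3$ there is an open set of masses for which a set of positive measure of spatial configurations, released from rest, gives bounded, collisionless motions which are quasi-periodic after regularization. For $N=3$, any two sufficiently small masses will do, and both light bodies come arbitrarily close to the heavy one without ever hitting it.
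\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Bounded free falls}
A \emph{free fall}, or brake orbit, is a motion of $N$ gravitating point masses which are all at rest at time $0$. It is determined by its initial configuration. Its energy is negative and its angular momentum is zero.

The first example to be integrated was Burrau's Pythagorean triangle \cite{Bu}, which V.~Szebehely and C.~F.~Peters \cite{SP} followed until one body escaped. T.~A.~Agekyan and J.~P.~Anosova \cite{AA} began the statistical study of this decay over the space of all triangles. Exceptional triangles exist. Periodic isosceles free falls with regularized collisions were constructed in \cite{MMV,Ch}, and thousands of collisionless periodic ones have been computed \cite{LL,HHDT}; see \cite{Mo} for an introduction. The stability of these orbits is among the questions left for future work in \cite{HHDT}. The review \cite{Ja} suggests that a free fall of three bodies is periodic, ends in triple collision, or breaks up. The measure-theoretic question behind this picture is whether almost every free fall is unbounded.

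The known sets of positive measure of bounded motions do not answer it. The planetary tori \cite{Ar,Fe04,CP} and the lunar tori \cite{Fe02,Zh} are built from Keplerian ellipses of which at least one is non-degenerate, so the bodies are never all at rest. The tori found by T.~Kapela and C.~Sim\'o \cite{KS} around the figure eight have zero angular momentum, but they also stay away from the states of rest. In a free fall near a Keplerian limit, \emph{all} the ellipses are degenerate and pass through the central body. One has to deal with double collisions and, at the same time, to keep away from triple collisions forever.

For the first difficulty we use the idea by which L.~Zhao \cite{Zh}, following A.~Chenciner and J.~Llibre \cite{CL} and J.~F\'ejoz \cite{Fe02}, obtained almost-collision orbits in the spatial lunar problem. One builds KAM tori of the regularized system around degenerate ellipses, allows them to meet the collision set, and then shows by transversality that almost all orbits miss that set. For the second difficulty we lock the bodies in a resonance, so that they visit the centre in turn, as in Schubart's orbit \cite{Sc}.

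We call a free fall \emph{bounded quasi-periodic} if it is defined for all $t\in\R$ without collision, is bounded, and lies, after regularization and reduction by rotations, on an invariant torus of dimension $3N-6$ whose flow is a time change of a minimal linear flow. Such a motion has none of the three fates listed above. We prove

\begin{theo}\label{thm:N}
For every $N\ge3$ there is a non-empty open set of masses in $(0,\infty)^N$ for which the configurations with a bounded quasi-periodic free fall contain a set of positive Lebesgue measure in $(\R^3)^N$.
\end{theo}

\begin{theo}\label{thm:3}
Let $m_1,m_2>0$, and let $\mathcal U\subset(\R^3)^3$ be a neighborhood of a collinear configuration in which $q_0$ lies strictly between $q_1$ and $q_2$. For the masses $1,\eps m_1,\eps m_2$, with any sufficiently small $\eps>0$, the set $\mathcal U$ contains a set of positive measure of configurations whose free fall is bounded quasi-periodic and satisfies
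$$\liminf_{t\to\pm\infty}|q_1-q_0|=\liminf_{t\to\pm\infty}|q_2-q_0|=0 .$$
\end{theo}

These motions surround a periodic free fall of the regularized problem, which we prove to be elliptic with non-degenerate torsion. We know of no earlier proof, for any $N\ge3$ and any masses, that bounded free falls have positive measure or that a periodic free fall is KAM stable. One of our masses is dominant. The question remains open for equal masses.

\subsection{Outline of the proof}
There is one body of mass $1$, and there are $n=N-1$ planets with masses of order $\eps$. For $\eps=0$ the planets bounce along $n$ distinct rays. We shall
\begin{enumerate}
\item choose resonant periods for which the collision times of different planets are separated by at least a small time $\tau$, and obtain an analytic return map by regularization (Section \ref{sec:reg});
\item expand the resonant average of the perturbing function as $\tau\to0$ (Section \ref{sec:av}); its quartic terms are then dominated by the passages near triple collision, which makes them computable;
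\item continue a critical point of this average, in Poincar\'e's manner, to a fixed point of the return map, and show that its Birkhoff normal form is non-degenerate (Section \ref{sec:nf});
\item deduce that a set of positive measure of states of rest lies on invariant tori (Section \ref{sec:kam});
\item prove that almost none of these states leads to a collision (Section \ref{sec:tr}).
\end{enumerate}
The last step needs a different argument from that of \cite{Zh}. Our states of rest are isolated on each torus, so a statement about almost every orbit of a torus says nothing about them. Indeed, for $\eps=0$ every free fall has collisions.

The parameters are chosen in the following order: the mass ratios and approximate semi major axes of the planets, then $\tau$, then $\eps$, and last the size $\rho$ of the tori.

\section{Hamiltonian formalism}\label{sec:ham}

\subsection{The Hamiltonian}
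The masses are $1,\eps m_1,\dots,\eps m_n$ and the gravitational constant is $1$. In the barycentric frame put $Q_i=q_i-q_0$, $P_i=m_i\dot q_i$ and $r_i=|Q_i|$. The motion is governed by $F=F_{Kep}+\eps F_{pert}$, where
$$F_{Kep}=\sum_{i=1}^n\Bigl(\frac{|P_i|^2}{2m_i}-\frac{m_i}{r_i}\Bigr),\qquad
F_{pert}=\frac12\Bigl|\sum_i P_i\Bigr|^2-\sum_{i<j}\frac{m_im_j}{|Q_i-Q_j|}.$$
The states of rest are given by $P=0$. A free fall of three bodies is planar, so for $n=2$ we work in the plane, and read $S^1$ and $SO(2)$ for $S^2$ and $SO(3)$.

\subsection{Coordinates near degenerate ellipses}
A non-circular Keplerian ellipse is determined by its semi major axis $a$, the direction $\xi\in S^2$ of its apocentre, and a vector $c\perp\xi$. With $e=\sqrt{1-|c|^2/a}$ and $u=v/\sqrt a$, the motion is
\begin{equation}\label{eq:kep}
Q=a(e-\cos u)\,\xi-\sqrt a\,\sin u\;c,\qquad r=a(1-e\cos u),\qquad t=a^{3/2}(u-e\sin u).
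\end{equation}
Here $t$ is the time from pericentre, and $dt=r\,dv$. The leading terms at $(v,c)=0$ are those of the parabolic motion
\begin{equation}\label{eq:par}
Q=\tfrac12(v^2-|c|^2)\,\xi-vc,\qquad r=\tfrac12(v^2+|c|^2),\qquad t=\tfrac16v^3+\tfrac12|c|^2v .
\end{equation}

Let $E_i=-m_i/2a_i$, let $s_i$ be the Keplerian time from apocentre, and let $p_i=m_ic_i\in T^*_{\xi_i}S^2$. At apocentre $Q_i=r_i\xi_i$ and $P_i=p_i/r_i$, so $P_i\cdot dQ_i=p_i\cdot d\xi_i$ there. Hence the symplectic form is $\sum_i\bigl(dE_i\wedge ds_i+d(p_i\cdot d\xi_i)\bigr)$. The total angular momentum is $\sum_i\xi_i\times p_i$.

We work near a configuration of distinct directions $\xi_1,\dots,\xi_n$. The rotation group acts freely there. The reduced space at zero angular momentum has the canonical coordinates $(E_i,s_i)$ and $(G,\theta)$, where $\theta\in\R^{2n-3}$ is a local coordinate on $(S^2)^n/SO(3)$. We fix a local slice $\xi=\xi(\theta)$. Each $p_i$ is then a linear function of $G$. This function is not zero, since the angular momentum of planet $i$ in a plane containing $\xi_i$ and $\xi_j$ can be cancelled by planet $j$. Time reversal is
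$$R(E,s,G,\theta)=(E,-s,-G,\theta).$$

\section{Regularization}\label{sec:reg}

\subsection{Resonant periods}
For small $\tau>0$ we choose the periods $T_i=2\pi a_i^{3/2}$ in the form
\begin{equation}\label{eq:res}
T_i=2^i\,\mathfrak p_i\,\tau,\qquad \mathfrak p_1,\dots,\mathfrak p_n\ \text{ distinct odd primes}.
\end{equation}
The ratio of consecutive primes tends to $1$, so we can make the $a_i$ tend to any prescribed positive values as $\tau\to0$. Let $E_i^0$ be the corresponding energies, $h=\sum E_i^0$, and $T$ the least common multiple of the $T_i$.

For $i<j$ the greatest common divisor of $T_i$ and $T_j$ is $2^i\tau$, and $T_i-T_j$ is an odd multiple of it. Release the planets from rest, with $\eps=0$. Planet $i$ reaches the origin at the times $T_i(\Z+\frac12)$. So the collision times of planets $i$ and $j$ differ by elements of $2^i\tau(\Z+\frac12)$. As the rays are distinct, $Q_i\ne Q_j$ at all times. We call this motion the \emph{reference orbit}.

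\subsection{The regularized Hamiltonian}
We apply the Kustaanheimo--Stiefel transformation \cite{SS} to each planet, in the quaternionic form used in \cite{Zh}:
$$Q_i=\bar z_i\,\mathbf i\,z_i,\qquad P_i=\frac{\bar z_i\,\mathbf i\,w_i}{2|z_i|^2},\qquad \operatorname{Re}(\bar z_i\,\mathbf i\,w_i)=0 .$$
Away from $z_i=0$ this is a symplectic reduction by a circle action. As in \cite{AZ}, we take $\mathcal F=r_1\cdots r_n\,(F-h)$. The functions $r_i$, $r_iP_i$, $r_i|P_i|^2$, $Q_i\cdot P_i$ and $Q_i\times P_i$ are polynomials in $(z_i,w_i)$. So $\mathcal F$ is analytic, in $\eps$ as well, wherever the $Q_i$ are pairwise distinct. Its flow on $\{\mathcal F=0\}$ extends that of $F$ on $\{F=h\}$, with a change of time, through the collisions of one planet with the central body.

\subsection{The return map}
The section $\{F=h,\ s_1=0\}$ of the reduced space has the canonical coordinates $x=(E,s,G,\theta)$, where now $E=(E_2,\dots,E_n)$ and $s=(s_2,\dots,s_n)$. The states of rest form the subspace
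$$\Lambda=\{s=0,\ G=0\}=\operatorname{Fix}R .$$
Let $\Pi$ be the return map of the regularized flow after a physical time close to $T$. Let $U(s,G,\theta)$ be the time average of $F_{pert}$ along the $T$-periodic Keplerian motion through $(E^0,s,G,\theta)$. For $y=(y_2,\dots,y_n)$ put
$$\kappa(y)=\sum_{i=1}^n\frac{3a_i}{m_i}\,y_i^2,\qquad y_1=-(y_2+\dots+y_n).$$

\begin{lem}\label{lem:map}
Near the reference orbit and for small $\eps$, the map $\Pi$ is symplectic and analytic in $(x,\eps)$, and $R\Pi R=\Pi^{-1}$. The function $U$ is analytic and even in $(s,G)$. The image $x'=\Pi(x)$ satisfies
\begin{align*}
s'-s&=-\tfrac T2\nabla\kappa(E-E^0)+O(|E-E^0|^2+\eps),\\
(E'-E,\ G'-G,\ \theta'-\theta)&=\eps T\,(-\partial_sU,\ -\partial_\theta U,\ \partial_GU)+O(\eps|E-E^0|+\eps^2).
\end{align*}
\end{lem}

\begin{proof}
The reference orbit is a compact arc of an analytic Hamiltonian flow, transverse to the section at its ends. This and reversibility give the claims on $\Pi$. They also give those on $U$, because $TU$ is the integral of the analytic function $r_1\cdots r_nF_{pert}$ with respect to the regularized time.

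The first formula follows from $d\log T_i/dE_i=3a_i/m_i$. If no $c_i$ vanishes, the Keplerian motion has no collision, and the second formula is Hamilton's equations integrated to first order in $\eps$. Such points are dense, so the formula holds everywhere.
\end{proof}

During one return the reference orbit has finitely many collisions. At a collision of planet $i$ the equation $\mathcal F=0$ gives $w_i\ne0$, and the orbit crosses the hypersurface $Q_i\cdot P_i=\frac12\operatorname{Re}(\bar z_iw_i)=0$ transversally. Nearby orbits therefore have a corresponding \emph{passage} through this hypersurface. Let $J(x)$ be the value of $Q_i\times P_i$ at the passage. It is analytic in $(x,\eps)$, and
\begin{equation}\label{eq:J}
J=\xi_i\times p_i+O(\eps).
\end{equation}
At the passage $|J|=|Q_i||P_i|=\frac12|z_i||w_i|$. So \emph{the orbit of $x$ has a collision before its return if and only if one of the finitely many functions $J$ vanishes at $x$.}

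\section{The averaged system}\label{sec:av}

\subsection{Resonances of high order}
We first define the quantities which describe $U$ as $\tau\to0$. Fix a pair $i<j$ and let $\chi_{ij}=\xi_i\cdot\xi_j<1$. The variable $v=(v_i,v_j)$ of \eqref{eq:kep} runs over a torus. At fixed $v\ne0$ expand
$$\Gamma=\frac{r_ir_j}{|Q_i-Q_j|}=\sum_{l\ge0}\Gamma_l ,$$
with $\Gamma_l$ homogeneous of degree $l$ in $(c_i,c_j)$. Let $\Gamma^0$ and $\Gamma^0_l$ be the same functions for the motions \eqref{eq:par}. Then $\Gamma_l^0$ is homogeneous of degree $2-l$ in $v$, and it is the leading term of $\Gamma_l$ at $v=0$. Put
$$V_{ij}=\frac1{T_iT_j}\iint\Gamma_0\,dv,\qquad B_{ij}=\frac2{T_iT_j}\iint\Gamma_2\,dv,\qquad \hat B_{ij}=\frac1{3T_iT_j}\oint_{|v|=1}\Gamma^0_4 .$$
Let $V$, $B$, $\hat B$ be the sums of these terms over $i<j$ with the weights $m_im_j$. Thus $V$ is a function of $\xi$, while $B$ and $\hat B$ are a quadratic and a quartic form in $c$, hence in $G$.

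Next, with $r=(9(t+1)^2/2)^{1/3}$ and $r'=(9t^2/2)^{1/3}$, put
\begin{equation}\label{eq:C}
C(\chi)=\int_\R\Bigl[-\frac\chi2(\dot r-\dot r')^2+\frac{1/r+1/r'}{2\sqrt{2-2\chi}}-\frac1{\sqrt{r^2+r'^2-2\chi rr'}}\Bigr]dt .
\end{equation}
The singularities of the integrand have order $-2/3$, and it is $O(|t|^{-5/3})$ at infinity, so the integral converges absolutely. With $Z_k=\sum_{q\in\Z+1/2}|q|^{1/3-k}$, define two forms in $\sigma\in\R^n/\R(1,\dots,1)$:
$$A(\sigma)=\frac{2Z_2}9\sum_{i<j}\frac{m_im_jC(\chi_{ij})}{2^{2i/3}\,T_iT_j}(\sigma_i-\sigma_j)^2,\qquad
\hat A(\sigma)=\frac{10Z_4}{243}\sum_{i<j}\frac{m_im_jC(\chi_{ij})}{2^{8i/3}\,T_iT_j}(\sigma_i-\sigma_j)^4 .$$

Set $s=\tau^{2/3}\sigma$, and let $U_{k,l}$ be the part of the Taylor series of $U$ at $s=0$, $G=0$ which has degree $k$ in $\sigma$ and degree $l$ in $G$. Its coefficients depend on $\theta$. It vanishes when $k+l$ is odd.

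\begin{prop}\label{prop:asym}
As $\tau\to0$, locally uniformly in the masses, the semi major axes and the distinct directions,
\begin{enumerate}
\item[(i)] $U_{0,0}=\mathrm{const}-V+o(1)$ and $U_{0,2}=-\frac12B+o(1)$;
\item[(ii)] $U_{0,4}=-\log(1/\tau)\,\hat B+O(1)$;
\item[(iii)] $U_{k,l}=O(\tau^{(4-k-l)/3})$ for $k\ge1$;
\item[(iv)] $U_{2,0}=-\frac12\tau^{2/3}(A+o(1))$ and $U_{4,0}=-\hat A+o(1)$.
\end{enumerate}
The estimates \textup{(i)--(iii)} may be differentiated with respect to $\theta$.
\end{prop}

The proof is in Appendix \ref{app:A}.

\subsection{A non-degeneracy condition}
Let $H$ be a quartic form, identified with its symmetric $4$-linear form. Its \emph{torsion matrix} on vectors $e_\alpha$ is
$$M_{\alpha\alpha}=H(e_\alpha),\qquad M_{\alpha\alpha'}=2H(e_\alpha,e_\alpha,e_{\alpha'},e_{\alpha'})\quad(\alpha\ne\alpha').$$
The average of $H(\sum_\alpha\sqrt{I_\alpha}\sin\varphi_\alpha\,e_\alpha)$ over the angles is $\frac38\sum M_{\alpha\alpha'}I_\alpha I_{\alpha'}$. We call $M$ \emph{regular} if it is invertible and has no zero on its diagonal. This does not depend on the lengths of the $e_\alpha$. A frequency vector $\omega$ is called \emph{non-resonant} if $k\cdot\omega\neq0$ for all integer vectors with $0<\sum|k_\alpha|\le4$.

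\begin{condition}\label{cond}
The data $(m,a,\xi)$ are \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] The configuration $\xi$ is a non-degenerate local minimum of $V$ modulo rotations, and $A$ and $B$ are positive definite.
\item[(b)] The \emph{fast} linear system $\frac12(\kappa(y)+A(\sigma))$ has a non-resonant frequency vector, and so does the \emph{slow} linear system $\frac12(B(G)+V''(\theta))$. Here $V''$ is the Hessian form at the minimum.
\item[(c)] The torsion matrix of $\hat A$ on the $\sigma$-directions of the fast normal modes is regular, and so is that of $\hat B$ on the $G$-directions of the slow normal modes.
\end{enumerate}
\end{condition}

This condition is open in $(m,a)$, the minimum $\xi$ being continued by the implicit function theorem.

\begin{prop}\label{prop:adm}
For $n=2$, all data with $\xi_2=-\xi_1$ are admissible. For every $n\ge3$, admissible data exist.
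\end{prop}

The proof is in Appendix \ref{app:B}. For $n\ge3$, two planets fall along almost opposite rays, and the others, which are much lighter, fall in the equatorial plane between them.

\section{Normal forms}\label{sec:nf}

Fix admissible data, and periods \eqref{eq:res} whose semi major axes tend to the given ones. The section has dimension $2d$, with $d=3n-4$.

\begin{prop}\label{prop:nf}
For each small enough $\tau$ there is $\eps_0>0$, locally uniform in $m$, such that for $0<\eps<\eps_0$ the map $\Pi$ has a fixed point $x_\eps\in\Lambda$ with the following property. There are analytic symplectic coordinates $\zeta\in\C^d$ centred at $x_\eps$ in which $R\zeta=\bar\zeta$ and
\begin{equation}\label{eq:bnf}
\Pi(\zeta)_\alpha=\zeta_\alpha\exp\bigl(\ii(\varpi+\mathcal TI)_\alpha\bigr)+O(|\zeta|^4),\qquad I_\alpha=\tfrac12|\zeta_\alpha|^2,\quad\det\mathcal T\ne0 .
\end{equation}
\end{prop}

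The proof occupies the rest of this section.

\subsection{The fixed point}
By Proposition \ref{prop:asym}(i) and parity, $U$ has a critical point $(0,0,\theta_\tau)$, where $\theta_\tau$ tends to the minimum of $V$. Completing the square, we write the quadratic part of $U$ at this point as
\begin{equation}\label{eq:U2}
-\tfrac12\tau^{2/3}A_\tau(\sigma-LG)-\tfrac12B_\tau(G)-\tfrac12V_\tau(\theta-\theta_\tau).
\end{equation}
By (i), (iii) and (iv), the matrix $L$ is bounded and $(A_\tau,B_\tau,V_\tau)\to(A,B,V'')$. So for small $\tau$ the critical point is non-degenerate, and the two linear systems formed with $A_\tau,B_\tau,V_\tau$ are non-resonant.

Fix such a $\tau$. By Lemma \ref{lem:map}, the implicit function theorem applies at $\eps=0$ to the equations $s'-s=0$ and $\eps^{-1}(E'-E,G'-G,\theta'-\theta)=0$. It gives a locally unique fixed point $x_\eps=(E^0,0,0,\theta_\tau)+O(\eps)$. Since $Rx_\eps$ is also fixed, $x_\eps\in\Lambda$.

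\subsection{An interpolating Hamiltonian}
Move the origin to $x_\eps$, and put $\delta=\sqrt\eps$ and $E=\delta y$. The symplectic form becomes $\Omega_\delta=\delta\,dy\wedge ds+dG\wedge d\theta$. The map $\Pi$ is analytic in $\delta$, and
\begin{align*}
s'-s&=-\tfrac12\delta T\,\nabla\kappa(y)+O(\delta^2),& y'-y&=-\delta T\,\partial_sU+O(\delta^2),\\
\theta'-\theta&=\delta^2T\,\partial_GU+O(\delta^3),& G'-G&=-\delta^2T\,\partial_\theta U+O(\delta^3).
\end{align*}
Composition with $\Pi$ is an automorphism of the algebra of $3$-jets at the origin, and it is $O(\delta)$-close to the identity. Its logarithm is a derivation, that is, the $3$-jet of a vector field, which we write as $\eps TY$. The series of the logarithm shows that the components of $\eps TY$ are given by the four formulas above, with remainders of the same orders.

The Lie derivative along $\eps TY$ is a small operator on $2$-jets of forms, and its exponential fixes $\Omega_\delta$. It therefore annihilates $\Omega_\delta$. So $Y$ is the Hamiltonian vector field, for $\Omega_\delta$, of an $R$-invariant polynomial
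$$K_\delta=-\tfrac12\kappa(y)+U^{\le4}+O(\delta)$$
of degree $4$, where $U^{\le4}$ consists of the Taylor terms of $U$ of degrees $2$ to $4$ at the critical point. The maps $\Pi$ and $\exp(\eps TY)$ have the same $3$-jet.

\subsection{The limit $\eps\to0$}
Let $Y_1$ be the linear part of $Y$. By \eqref{eq:U2}, the matrix $\delta Y_1$ has a limit as $\delta\to0$. This limit has simple non-zero imaginary eigenvalues on $\{G=\theta=0\}$, and vanishes on the complementary space $\{y=0,\ \sigma=LG\}$. So $Y_1$ has two invariant subspaces which are $O(\delta)$-close to these two. On the second one, in the coordinates $(G,\theta)$, it tends to the vector field of $-\frac12(B_\tau+V_\tau)$, whose eigenvalues are simple too.

Normalizing in each eigenplane, we obtain linear coordinates $\zeta_\alpha=\sqrt{2I_\alpha}\,e^{\ii\varphi_\alpha}$ which converge as $\delta\to0$. In them $R\zeta=\bar\zeta$, the quadratic part of $K_\delta$ is $-\omega\cdot I$, and
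$$\Omega_\delta=\delta\,dI'\wedge d\varphi'+dI''\wedge d\varphi'' .$$
One prime marks the fast modes and two primes the slow ones. In the limit, $\zeta'$ and $\zeta''$ are normal coordinates for the variables $(y,\sigma-LG)$ and $(G,\theta)$ respectively.

The frequency vector $-(\omega'/\delta,\omega'')$ is non-resonant for small $\delta$. Let $\sum_kh_k(I)e^{\ii k\cdot\varphi}$ be the cubic part of $K_\delta$, and $\langle K^{(4)}\rangle$ the angular average of its quartic part. Two Lie transformations, both commuting with $R$, give the Birkhoff normal form $-\omega\cdot I+\mathcal N_\delta(I)$, where
\begin{equation}\label{eq:N}
\mathcal N_\delta=\langle K^{(4)}\rangle+\frac12\sum_{k\ne0}\frac{\tilde k\cdot\partial_I|h_k|^2}{\tilde k\cdot\omega},\qquad\tilde k=(k'/\delta,\ k'').
\end{equation}
This quadratic form has a limit $\mathcal N_0$. It is given by the same formula for $K_0$, with $\tilde k=(k',0)$ if $k'\ne0$ and $\tilde k=(0,k'')$ otherwise.

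\subsection{The limit $\tau\to0$}
We evaluate $\mathcal N_0$ in the fast variables $\tilde\sigma=\sigma-LG$ and $\tilde y=\tau^{-1/3}y$. This divides $I'$ by $\tau$ and multiplies $\omega'$ by $\tau$, so the formula for $\mathcal N_0$ keeps its form. The fast quadratic part becomes $-\frac12\tau^{2/3}(\kappa(\tilde y)+A_\tau(\tilde\sigma))$. Hence the divisors have order exactly $\tau^{2/3}$ when $k'\neq0$, and order exactly $1$ when $k'=0$.

By Proposition \ref{prop:asym}, the cubic terms containing $\tilde\sigma$ have coefficients $O(\tau^{2/3})$, and the others are bounded. The sum in \eqref{eq:N} is therefore bounded, and its part quadratic in $I'$ is $O(\tau^{2/3})$. The quartic terms are $-\hat A(\tilde\sigma)+o(1)$ in $\tilde\sigma$ alone and $-\log(1/\tau)(\hat B(G)+o(1))$ in $G$ alone; all the others are bounded. Thus $\mathcal N_0$ has the matrix
$$-\frac38\begin{pmatrix}M'+o(1)&O(1)\\ O(1)&\log(1/\tau)\,(M''+o(1))\end{pmatrix},$$
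where $M'$ and $M''$ are the two regular matrices of Condition \ref{cond}(c). For small $\tau$ this matrix is regular.

We now fix $\tau$. For small $\delta$, the form $\mathcal N_\delta$ is non-degenerate and its diagonal coefficients are bounded away from $0$. Taking the flow for the time $\eps T$, and absorbing the factor $\delta$ of $\Omega_\delta$ into $\zeta'$, we get \eqref{eq:bnf}. All the conditions used are open, and all the estimates are locally uniform in $m$. Proposition \ref{prop:nf} is proved.

\section{Application of a KAM theorem}\label{sec:kam}

Let $\mathcal D\subset(0,\infty)^d$ be a closed ball. From now on we use the rescaled actions given by $\zeta_\alpha=\rho\sqrt{2I_\alpha}\,e^{\ii\varphi_\alpha}$. On a fixed complex neighborhood of $\T^d\times\mathcal D$, the map \eqref{eq:bnf} is exact symplectic and reads
$$(\varphi,I)\mapsto(\varphi+\varpi+\rho^2\mathcal TI,\ I)+O(\rho^3).$$
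We use the KAM theorem with Whitney-smooth dependence on the tori. It is due to J.~P\"oschel \cite{Po} and, for maps with a small twist, to Z.~Shang \cite{Sh}. With a Diophantine constant equal to a small multiple of $\rho^2$, it takes the following form.

\begin{theo}\label{thm:kam}
Let $\Pi$ be a real analytic symplectic map of the form \eqref{eq:bnf}, and let $\eta'>0$. For all small $\rho$ there are a closed set $\mathcal D_\rho\subset\mathcal D$ with $\operatorname{meas}(\mathcal D\setminus\mathcal D_\rho)<\eta'$, and a $C^1$ embedding $\Psi:\T^d\times\mathcal D\to\T^d\times\R^d$ which is $\eta'$-close to the inclusion in the $C^1$ norm, such that
$$\Pi\circ\Psi(\varphi,I)=\Psi(\varphi+\varpi+\rho^2\mathcal TI,\ I)\qquad\text{for }I\in\mathcal D_\rho .$$
For these $I$ the translation is Diophantine, hence minimal.
\end{theo}

The set $\Lambda=\{\zeta\in\R^d\}$ contains $\{\varphi=0\}$. Let $\mathcal D'$ be the ball concentric with $\mathcal D$ and of half its radius. If $\eta'$ is small, there is a $C^1$-small function $\varphi(I)$ on $\mathcal D'$ such that
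\begin{equation}\label{eq:rest}
I\longmapsto x(I)=\Psi(\varphi(I),I)
\end{equation}
is a $C^1$ embedding of $\mathcal D'$ into $\Lambda$, and $\mathcal D'\cap\mathcal D_\rho$ has positive measure. So
$$\Lambda_\rho=x(\mathcal D'\cap\mathcal D_\rho)$$
is a subset of positive measure of $\Lambda$, and each of its points lies on an invariant torus.

\section{Transversality}\label{sec:tr}

\subsection{The states of rest and the collision set}

\begin{lem}\label{lem:germ}
After decreasing $\eps_0$, the following holds. For every passage and every $k\ge0$, the germ at $x_\eps$ of the restriction of $J\circ\Pi^k$ to $\Lambda$ is not zero.
\end{lem}

\begin{proof}
Suppose that this germ vanishes. We first bound $k$ independently of $\eps$.

By \eqref{eq:J}, some component of $J$ has the form $f=f_0+\eps f_1$, where $f_0$ is a non-zero linear function of $G$ with coefficients depending on $\theta$, and $f_1$ is analytic in $(x,\eps)$. Choose a slow mode $\alpha$ such that $df_0$ does not vanish on its limiting eigenplane.

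In the linear coordinates of Section \ref{sec:nf} we look for a polynomial map $S(z)$ of degree $3$ in $(z,\bar z)$, tangent to the inclusion of the $\zeta_\alpha$-plane, which carries $\dot z=\ii(-\omega_\alpha+b|z|^2)z$ to $Y$ up to order $3$. We solve for its coefficients degree by degree. The fast components of $Y$ are $O(1/\delta)$, and the corresponding divisors have order $1/\delta$. The slow components are bounded, and by non-resonance their divisors are bounded away from $0$, except for the monomial $z|z|^2$ in the component $\alpha$. We give that monomial the coefficient $0$; its equation determines the Birkhoff coefficient $b=\frac12\partial^2\mathcal N_\delta/\partial I_\alpha^2$. So $S$ has bounded coefficients and $b$ is bounded away from $0$ as $\eps\to0$. By uniqueness $RS(z)=S(\bar z)$.

For real $z$ we thus have $S(z)\in\Lambda$ and
$$\Pi^kS(z)=S\bigl(ze^{\ii(\phi+\psi z^2)}\bigr)+O(z^4),\qquad\phi=-k\eps T\omega_\alpha,\quad\psi=k\eps Tb .$$
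Since $f_0\circ R=-f_0$, we have $f_0(S(z))=(b_0+O(z))\operatorname{Im}z$ for complex $z$, with $b_0$ bounded away from $0$. The vanishing of the coefficients of $z$ and $z^3$ in $f(\Pi^kS(z))$ gives
$$\sin\phi=O(\eps),\qquad\psi\cos\phi=O(|\sin\phi|)+O\bigl(\eps(1+|\psi|)\bigr),$$
with constants independent of $k$. Hence $\psi=O(\eps)$, that is, $k\le k_0$ with $k_0$ independent of $\eps$.

For $k\le k_0$, the function $J\circ\Pi^k$ is analytic on a connected neighborhood in $\Lambda$ which is independent of $\eps$. It suffices to show that its term of order $\eps$ is not identically zero. Let the passage be that of planet $i$, at the time $t_*>0$ on the reference orbit. We have
$$\frac d{dt}(Q_i\times P_i)=\eps\sum_{j\ne i}\Bigl(P_j\times P_i+m_im_j\frac{Q_i\times Q_j}{|Q_i-Q_j|^3}\Bigr),$$
and this equation is analytic in the regularized time. So at $E=E^0$ the term of order $\eps$ is
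$$\sum_{j\ne i}m_im_j\,\Theta_j(\xi_i\cdot\xi_j)\;\xi_i\times\xi_j,\qquad
\Theta_j(\chi)=\int_0^{t_*}\Bigl[\frac{r_ir_j}{(r_i^2+r_j^2-2\chi r_ir_j)^{3/2}}-\dot r_i\dot r_j\Bigr]dt .$$
Each $\Theta_j$ is analytic and strictly increasing for $\chi<1$. Move one $\xi_j$ along a great circle through $\xi_i$, and let $\vartheta$ be the angle between them. If the sum vanished identically, then $\Theta_j(\cos\vartheta)\sin\vartheta$ would be constant on an interval, hence on $(0,2\pi)$. The constant would be $0$, as we see at $\vartheta=\pi$. This contradicts the monotonicity of $\Theta_j$.
\end{proof}

The domain of $\Pi^k$ may shrink as $k$ grows, so analyticity alone does not finish the proof. For large $k$ we use the torsion.

Passages with $J(x_\eps)\ne0$ produce no collision near $x_\eps$. For each of the other passages take the component $f$ used above; then $f(x_\eps)=0$ and $df(x_\eps)\ne0$. As $\rho\to0$, the function $f/\rho$ converges in $C^1$ to
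\begin{equation}\label{eq:lin}
f_*(\varphi,I)=\sum_\alpha b_\alpha\sqrt{I_\alpha}\,\cos(\varphi_\alpha-\varphi_\alpha^0),\qquad(b_\alpha)\ne0 .
\end{equation}
Choose the ball $\mathcal D$ so that none of the finitely many functions $\sum_\alpha\pm b_\alpha\sqrt{I_\alpha}$ vanishes on it. Then $\partial_\varphi f_*\ne0$ wherever $f_*=0$.

\begin{lem}\label{lem:null}
If $\eta'$ and then $\rho$ are small enough, almost no point of $\Lambda_\rho$ leads to a collision.
\end{lem}

\begin{proof}
By reversibility it suffices to treat positive times. Fix a passage with $J(x_\eps)=0$, and fix $k\ge0$. The function $\tilde f=f\circ\Psi/\rho$ is $C^1$-close to $f_*$, so $|\partial_\varphi\tilde f|$ is bounded below on its zero set. By \eqref{eq:rest}, if $I\in\mathcal D'\cap\mathcal D_\rho$ and $J(\Pi^kx(I))=0$, then
$$\tilde f\bigl(\varphi(I)+k\varpi+k\rho^2\mathcal TI,\ I\bigr)=0 .$$
The left side is a $C^1$ function on $\mathcal D'$, with gradient $k\rho^2\mathcal T\partial_\varphi\tilde f+O(1)$. So there is $C_0$, independent of $\rho$, such that for $k\ge C_0\rho^{-2}$ its zero set is contained in a $C^1$ hypersurface. This set has measure zero.

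Now let $k\le C_0\rho^{-2}$. Choose $C_1$, independent of $\rho$, with $\Lambda_\rho\subset\{|\zeta|<C_1\rho\}$. By \eqref{eq:bnf}, one iteration changes $|\zeta|$ by $O(\rho^4)$ as long as $|\zeta|<2C_1\rho$. So $k$ iterations change it by $O(\rho^2)$, and $J\circ\Pi^k$ is analytic on the whole ball $\Lambda\cap\{|\zeta|<C_1\rho\}$. By Lemma \ref{lem:germ} it is not identically zero there. Its zero set again has measure zero.

The union over all passages and all $k$ is countable.
\end{proof}

\subsection{Conclusion}
Almost every point of $\Lambda_\rho$ is thus a state of rest whose orbit has no collision and stays close, modulo rotations, to the reference orbit. Each return takes a time close to $T$, so the motion is defined for all time. It is bounded, and in the regularized reduced system it lies on the suspension of a minimal translation of $\T^d$. This is a torus of dimension $d+1=3N-6$.

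Through $Q_i=2a_i\xi_i$, the space $\Lambda$ is locally diffeomorphic to the level $h$ of the potential energy, modulo rotations. Translations, rotations and dilations of the initial configuration preserve bounded quasi-periodic free falls. By Fubini's theorem we get a set of positive measure in $(\R^3)^N$. This holds for $N=3$ too, since the rotations of space carry a set of positive measure of planar triangles onto a set of positive measure of spatial ones.

By Proposition \ref{prop:adm} the construction applies for every $n\ge2$. It is valid for $m$ in an open set and for $0<\eps<\eps_0$. Multiplying all masses by a constant only rescales time. This proves Theorem \ref{thm:N}.

For Theorem \ref{thm:3}, take $\xi_2=-\xi_1$ and $2a_i=|q_i-q_0|$. If $\tau$, $\eps$ and $\rho$ are small, a part of positive measure of our set lies in $\mathcal U$. The reflection of the plane commutes with $\Pi$. So by uniqueness the orbit of $x_\eps$ is collinear, and $J(x_\eps)=0$ for all passages of both planets. Each $J$ is now a scalar function. By \eqref{eq:lin} it takes both signs on each invariant torus, and hence vanishes somewhere on it. The minimum of $r_i$ during one return is a continuous function of $x$, and it is zero at such a point. Every half-orbit is dense in its torus. Therefore $\liminf_{t\to\pm\infty}r_i=0$ for $i=1,2$, and Theorem \ref{thm:3} is proved.

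\appendix

\section{Estimates of the averaged perturbing function}\label{app:A}

We prove Proposition \ref{prop:asym}. The average of $|P_i|^2$ depends only on $m_i$ and $a_i$. So $U=\mathrm{const}+\sum_{i<j}m_im_jU^{ij}$, where $U^{ij}$ is the time average of
$$f=\dot Q_i\cdot\dot Q_j-|Q_i-Q_j|^{-1}.$$
Fix the pair, and write $s=s_i-s_j$, $c=(c_i,c_j)$, $\tau'=2^i\tau$ and $\Delta=t_i-t_j$. The average is taken along the closed curve $\Delta\equiv s+\tau'/2\pmod{\tau'}$ of the $v$-torus, which is run through in the time $T_iT_j/\tau'$. Moreover
$$f\,dt_i\,dt_j=g\,dv,\qquad g=\partial_{v_i}Q_i\cdot\partial_{v_j}Q_j-\Gamma .$$
Away from $v=0$, and for small $c$, the function $g$ is smooth and $d\Delta=r_i\,dv_i-r_j\,dv_j\ne0$.

\subsection{Dyadic decomposition}
Let $\psi$ be a smooth cutoff function supported in a disc of the torus and vanishing near $v=0$. Choose a real determination of $\Delta$ on the disc. The image of the measure $\psi g\,dv$ under $\Delta$ has a smooth compactly supported density $\Phi_\psi(x,c)$, $x\in\R$. The contribution of $\psi$ to $T_iT_jU^{ij}$ is the Riemann sum
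$$\tau'\sum_{q\in\Z+1/2}\Phi_\psi(s+\tau'q,\ c).$$

Take a radial $\psi\ge0$, supported in $\frac12<|v|<2$, with $\sum_{\lambda\in2^\Z}\psi(v/\lambda)=1$. We use the cutoffs $\psi(v/\lambda)$ for $\lambda\le\lambda_0$, and complete them to a partition of unity by finitely many others.

Under $(v,c)\mapsto(\lambda v,\lambda c)$, the functions $\lambda^{-2}Q$, $\lambda^{-2}r$ and $\lambda^{-3}t$ of \eqref{eq:kep} extend analytically to $\lambda=0$, where they are given by \eqref{eq:par}. Since $\xi_i\ne\xi_j$, the same is true of $\lambda^{-2}g$ on the support of $\psi$. So the density belonging to the scale $\lambda$ is
$$\lambda\,\Phi(\lambda;\ x/\lambda^3,\ c/\lambda),$$
where $\Phi$ is smooth in all its arguments and in $\xi$, for $0\le\lambda\le\lambda_0$, and has uniformly bounded support in $x$.

At $s=0$, $c=0$ the curve stays at a distance at least $\mathrm{const}\cdot\tau^{1/3}$ from $v=0$. So the Taylor coefficients involve only the scales $\lambda\ge\lambda_\tau$, where $\lambda_\tau$ is a small constant times $\tau^{1/3}$. The Riemann sum at the scale $\lambda$ has the step $\tau'/\lambda^3$. Its contribution to $T_iT_j\,\partial_s^k\partial_c^lU^{ij}$ is therefore
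\begin{equation}\label{eq:scale}
\lambda^{4-3k-l}\Bigl(\int_\R\partial_x^k\partial_c^l\Phi(\lambda;x,0)\,dx+O(\tau/\lambda^3)\Bigr).
\end{equation}
The remaining cutoffs satisfy the same formula with $\lambda=1$. All of this may be differentiated in $\xi$.

\subsection{Summation over the scales}
If $k\ge1$, the integral in \eqref{eq:scale} vanishes, and the errors add up to $O(\tau^{(4-3k-l)/3})$. The substitution $s=\tau^{2/3}\sigma$ gives (iii).

If $k=0$ and $l\le2$, the errors add up to $o(1)$. The main terms tend to $\iint\partial_c^lg\,dv$, which converges absolutely. The term $\partial_{v_i}Q_i\cdot\partial_{v_j}Q_j$ has integral zero for every $c$. This gives (i).

If $k=0$ and $l=4$, the errors add up to $O(1)$. For the motions \eqref{eq:par}, the term $\partial_{v_i}Q_i\cdot\partial_{v_j}Q_j$ has degree $2$ in $c$. Since $\Gamma_4^0$ is homogeneous of degree $-2$ in $v$, each scale contributes to the quartic Taylor term the amount
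$$-\iint\psi\,\Gamma^0_4\,dv+O(\lambda)=-\log2\oint_{|v|=1}\Gamma^0_4+O(\lambda).$$
There are $\frac13\log_2(1/\tau)+O(1)$ scales. This gives (ii).

For (iv) we put $c=0$. Adding to $f$ an integrable function of $t_i$ alone, or of $t_j$ alone, does not change the $s$-derivatives of the average. So we may replace $f$ by the integrand of \eqref{eq:C}, evaluated at $r=r_i$, $r'=r_j$. Since $r_i\dot r_i^2=2-r_i/a_i$, the new function $g$ has the same smoothness and scaling properties. By homogeneity and the absolute convergence of \eqref{eq:C}, the new densities satisfy
$$\sum_{\lambda\in2^\Z}\lambda\,\Phi(0;\ x/\lambda^3,\ 0)=C(\chi_{ij})\,|x|^{1/3}\qquad(x\ne0).$$
The differentiated series converge locally uniformly.

Let $k=2$ or $4$. Replacing $\Phi(\lambda;\cdot)$ by $\Phi(0;\cdot)$ changes the contribution of the scale $\lambda$ by $O(\lambda^{5-3k})$. Removing the remaining cutoffs and adding the scales $\lambda>\lambda_0$ costs $O(1)$. The scales below $\lambda_\tau$ contribute nothing. Hence
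$$T_iT_j\,\partial_s^kU^{ij}=C(\chi_{ij})\,\tau'\sum_{q\in\Z+1/2}\partial_x^k|x|^{1/3}\Big|_{x=\tau'q}+O(\tau^{(5-3k)/3}).$$
Since $\partial_x^2|x|^{1/3}=-\frac29|x|^{-5/3}$ and $\partial_x^4|x|^{1/3}=-\frac{80}{81}|x|^{-11/3}$, this is (iv). \qed

\section{Frequencies and torsion of the limiting systems}\label{app:B}

\subsection{Opposite and perpendicular rays}
Let $\langle\cdot\rangle$ denote the average over independent rectilinear Keplerian motions, and let $D^2=r_i^2+r_j^2-2\chi r_ir_j$. Then
\begin{equation}\label{eq:V}
V_{ij}(\chi)=\langle D^{-1}\rangle,\qquad V_{ij}'=\langle r_ir_jD^{-3}\rangle>0,\qquad V_{ij}''=3\langle r_i^2r_j^2D^{-5}\rangle>0 .
\end{equation}

\begin{lem}\label{lem:pair}
Let $i\ne j$ and $\chi=\chi_{ij}$.
\begin{enumerate}
\item[(a)] $C(\chi)>0$ for $\chi\le0$.
\item[(b)] $B_{ij}$ is the sum of a form $b_{ij}|c_i|^2+b'_{ij}(c_i\cdot\xi_j)^2$ and the analogous form in $c_j$. We have $b'_{ij}\ge0$, and $b_{ij}>0$ for $\chi\in\{0,-1\}$. For $\chi=0$ both coefficients are $O(1/a_ia_j)$.
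\item[(c)] If $\chi=-1$ and $c_i\parallel c_j$, then $\hat B_{ij}$ is a positive multiple of $15(|c_i|^2-|c_j|^2)^2+84|c_i|^2|c_j|^2$.
\item[(d)] If $\chi=0$ and $c_j=0$, then $\hat B_{ij}$ is a negative multiple of $c_\perp^4+4c_\perp^2c_\parallel^2-4c_\parallel^4$, where $c_\parallel$ and $c_\perp$ are the components of $c_i$ along $\xi_j$ and $\xi_i\times\xi_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $r^2+r'^2-2\chi rr'\ge(2-2\chi)rr'$ and $2/\sqrt{rr'}\le1/r+1/r'$, with equality only for $r=r'$. So the integrand of \eqref{eq:C} is positive almost everywhere.

(b) The terms of $\Gamma_2$ which are bilinear in $(c_i,c_j)$ are odd in $v_i$, and have integral zero. For $c_j=0$, formula \eqref{eq:kep} gives
$$2\Gamma_2=\frac{r_j^2\bigl[(r_j-\chi r_i)\cos u_i-\chi r_i(1+\cos u_i)\bigr]}{D^3}\,|c_i|^2+\frac{3a_ir_ir_j^3\sin^2u_i}{D^5}\,(c_i\cdot\xi_j)^2 ,$$
where $r_i=a_i(1-\cos u_i)$. For $\chi\in\{0,-1\}$, the factor $(r_j-\chi r_i)/D^3$ decreases with $r_i$, and so increases with $\cos u_i$. Its product with $\cos u_i$ therefore has a positive integral. The other terms are non-negative. For $\chi=0$ both fractions are bounded by absolute constants, since $a_i\sin^2u_i\le2r_i$. The area of the torus is $T_iT_j/a_ia_j$.

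(c) Call the two planets $1$ and $2$, and let $c_1,c_2$ be the signed lengths of their vectors. In complex notation, \eqref{eq:par} reads $Q_1=\frac12(v_1-\ii c_1)^2$ and $Q_2=-\frac12(v_2-\ii c_2)^2$. On the circle $v_1+\ii v_2=e^{\ii\psi}$ this gives
$$2\Gamma^0=\frac{(\cos^2\psi+c_1^2)(\sin^2\psi+c_2^2)}{|1-z|},\qquad z=(c_2-\ii c_1)^2e^{-2\ii\psi}.$$
Now $|1-z|^{-1}=1+\operatorname{Re}z+\frac14|z|^2+\frac34\operatorname{Re}z^2+O(|z|^3)$. Put $p=c_1^2c_2^2$ and $q=(c_1^2-c_2^2)^2$. The mean value of $2\Gamma_4^0$ is
$$\tfrac1{32}(q+4p)-\tfrac3{64}(q-4p)+\tfrac14q+p=\tfrac1{64}(15q+84p).$$

(d) The function $\Gamma_4^0$ is even and homogeneous of degree $-2$ in $v$. So its integral over the circle is twice its integral over the line $v_i=1$. On this line, with $x=v_j^2$ and $\varrho=1+|c_i|^2$, we have $2\Gamma^0=\varrho x(x^2+\varrho^2+4xc_\parallel)^{-1/2}$. Subtracting $\varrho$ does not affect the quartic terms. Thus $\oint\Gamma^0_4$ is the quartic part of $\varrho^{3/2}\,\mathcal I(2c_\parallel/\varrho)$, where
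$$\mathcal I(t)=\int_0^\infty\Bigl(\frac x{\sqrt{1+2xt+x^2}}-1\Bigr)\frac{dx}{\sqrt x}.$$
In terms of Euler's Beta function, the coefficients of $1,t^2,t^4$ in $\mathcal I$ are $-\mathrm B(\frac34,\frac34)$, $\frac34\mathrm B(\frac74,\frac34)$ and $\frac{35}{16}\mathrm B(\frac{11}4,\frac74)$. They equal $-\mathrm B(\frac34,\frac34)$ times $1$, $-\frac38$ and $-\frac{21}{128}$. So the quartic part is $-\mathrm B(\frac34,\frac34)$ times
\[\tfrac38|c_i|^4+\tfrac34c_\parallel^2|c_i|^2-\tfrac{21}8c_\parallel^4=\tfrac38\bigl(c_\perp^4+4c_\perp^2c_\parallel^2-4c_\parallel^4\bigr).\qedhere\]
\end{proof}

For $n=2$ there is one fast mode and one slow mode. Formula \eqref{eq:V} and Lemma \ref{lem:pair}(a)--(c) then give the first assertion of Proposition \ref{prop:adm}.

\subsection{The equatorial planets}
Let $n\ge3$. Take $m_1=m_2=a_1=a_2=1$, and $m_i=\eta\mu_i$ for $i\ge3$; the small parameter $\eta$ will be chosen last. We call the first two planets \emph{heavy} and the others \emph{light}. Consider the configurations
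$$\xi_{1},\xi_2=\bigl(X,\pm\sqrt{1-|X|^2}\bigr),\quad X\in\R^2,\qquad\xi_i=(\cos\vartheta_i,\sin\vartheta_i,0)\quad(i\ge3).$$
They are the fixed points of the symmetry which reflects in the horizontal plane and exchanges the heavy planets. For $i\ge3$ we regard $\xi_i$ as a vector of $\R^2$, and put
$$\gamma_0=4V_{12}'(-1),\qquad\gamma_i=V_{1i}'(0),\qquad\gamma_i'=V_{1i}''(0).$$
With $b_{12}$ taken at $\chi=-1$, and the other coefficients at $\chi=0$, put also
$$\beta_0=\tfrac12b_{12},\qquad\beta_i=2b_{i1},\qquad\beta_i'=\tfrac12b'_{1i}.$$

On these configurations,
\begin{equation}\label{eq:Vsym}
V=V_{12}(2|X|^2-1)+2\eta\sum_{i\ge3}\mu_iV_{1i}(X\cdot\xi_i)+\eta^2\sum_{3\le i<j}\mu_i\mu_jV_{ij}(\chi_{ij}).
\end{equation}
The first term is $\mathrm{const}+\frac12\gamma_0|X|^2+O(|X|^4)$. Minimizing in $X$ near $0$ gives $X=O(\eta)$, and the value $\mathrm{const}+\eta^2\,\mathcal V(\vartheta)+O(\eta^3)$, where
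$$\mathcal V=\sum_{3\le i<j}\mu_i\mu_j\Bigl[V_{ij}\bigl(\cos(\vartheta_i-\vartheta_j)\bigr)-\frac{4\gamma_i\gamma_j}{\gamma_0}\cos(\vartheta_i-\vartheta_j)\Bigr].$$
At a minimum of $\mathcal V$, we call $\frac12\sum_{i\ge3}\beta_ip_i^2/\mu_i+\frac12\mathcal V''$ the \emph{ring system}. We regard its normal modes as vectors with the horizontal components $c_i=p_i/\mu_i$.

Write $A=\sum m_im_j\alpha_{ij}(\sigma_i-\sigma_j)^2$. At $X=0$, and for $i\geq 3$, define positive frequencies by
$$\omega_0^2=6\alpha_{12},\qquad\omega_i^2=3a_i(\alpha_{1i}+\alpha_{2i}),\qquad\nu_0^2=\gamma_0\beta_0,\qquad\nu_i^2=4\gamma_i'(b_{i1}+b_{i1}'),$$
and put
$$\Delta_i=2\beta_0\gamma_i'+\gamma_0\beta_i'-4\gamma_i^2\beta_i/\gamma_0,\qquad\hat B_*=\sum_{i\ge3}\mu_i\,\hat B_{1i}\big|_{c_1=0}.$$
By \eqref{eq:V}, both $\gamma_i$ and $\gamma_i'$ are $O(\langle1/r_i\rangle)=O(1/a_i)$. Restricting the average to $1\le r_i\le2$ gives $\gamma_i'\ge\mathrm{const}\cdot a_i^{-3/2}$. So by Lemma \ref{lem:pair}, as $a_i\to\infty$,
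\begin{equation}\label{eq:large}
\omega_i,\ \nu_i,\ \beta_i,\ \gamma_i\to0,\qquad\text{and eventually }\Delta_i>0 .
\end{equation}
Call a list of positive numbers \emph{lacunary} if each term exceeds three times the next. Such a list is non-resonant.

\begin{lem}\label{lem:ring}
One can choose $a_i$, $\mu_i$ and distinct $\vartheta_i$, for $3\le i\le n$, such that
\begin{enumerate}
\item $\vartheta$ is a non-degenerate local minimum of $\mathcal V$ modulo rotations;
\item the lists $(\omega_0,\omega_3,\dots,\omega_n)$ and $(\nu_0,\nu_3,\dots,\nu_n)$ are lacunary, and so is the list of the $n-3$ non-zero frequencies of the ring system;
\item the torsion matrix of $\hat B_*$ is regular on the vertical unit vectors of the light planets together with the $n-3$ ring modes;
\item all $\Delta_i$ are positive, and $\mu_3\Delta_3>\sum_{i>3}\mu_i\Delta_i$.
\end{enumerate}
\end{lem}

\begin{proof}
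Take $\mu_3=1$ and $a_3$ large. For $n=3$ the claims follow from \eqref{eq:large} and Lemma \ref{lem:pair}(d). Suppose that the planets of index less than $j$ have been chosen, with $a_i\ge a_3$. Planet $j$ adds to $\mathcal V$ a term $\mu_j\mathcal V_j(\vartheta_j)$. We first take $a_j$ large, and then $\mu_j$ small.

\emph{Choice of $a_j$.} The distribution of $r_j$ has the density $(\pi a_j)^{-1}\sqrt{r/(2a_j-r)}$. The angular derivatives of $1/D$ are $O(r_ir_j/(r_i+r_j)^3)$, locally uniformly in the angle $\vartheta\in(0,2\pi)$. The range $r_j>a_j$ contributes $O(a_j^{-2})$ to their averages, and dominated convergence applies on the rest. So for $l=1,2$, as $a_j\to\infty$,
$$\pi\sqrt2\,a_j^{3/2}\,\partial_\vartheta^lV_{ij}(\cos\vartheta)\to\langle r_i^{1/2}\rangle\,\mathcal E_l(\vartheta),\qquad
\mathcal E_l=\int_0^\infty\sqrt x\;\partial_\vartheta^l(1+x^2-2x\cos\vartheta)^{-1/2}\,dx .$$
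In the same way $a_j^{3/2}\gamma_j$ tends to an absolute constant. The function $\mathcal E_1$ tends to $-\infty$ at $0$ and to $+\infty$ at $2\pi$, because of the contribution of $x$ near $1$.

Put $x=e^t$, $\chi=\cos\vartheta$ and $W=(2\cosh t-2\chi)^{-1/2}$. Then
$$\mathcal E_2=\int_\R\cosh t\,\bigl[-\chi W^3+3(1-\chi^2)W^5\bigr]dt=3\int_\R\bigl[(1+\chi^2)\cosh t-2\chi\bigr]W^5\,dt ,$$
since the two integrands differ by $2\chi\,\partial_t(W^3\sinh t)$. Hence
$$\mathcal E_2\ge3\int_\R(\cosh t-1)(2\cosh t+2)^{-5/2}\,dt>0 .$$
If $a_3$ was taken large enough, then $\langle r_i^{1/2}\rangle$ is large and $\gamma_i$ is small, so these second derivatives dominate those of the cosine terms in $\mathcal V_j$. The limit of $a_j^{3/2}\mathcal V_j'$ then increases from $-\infty$ to $+\infty$, with positive derivative, between consecutive $\vartheta_i$. So for large $a_j$ the function $\mathcal V_j$ has a non-degenerate local minimum, at which $\beta_j\mathcal V_j''$ is as small as we wish. By \eqref{eq:large} we can fix $a_j$ so that $\omega_j$, $\nu_j$ and $(\beta_j\mathcal V_j'')^{1/2}$ extend the three lacunary lists.

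\emph{Choice of $\mu_j$.} Divide the $j$-th equation for a critical point of $\mathcal V$ by $\mu_j$. At $\mu_j=0$ the system is triangular, and the implicit function theorem continues the critical point. The ring modes are the eigenvectors of $\operatorname{diag}(\mu_i)^{-1}\,\mathcal V''\operatorname{diag}(\beta_i)$. This matrix is smooth at $\mu_j=0$. There it is block triangular with simple eigenvalues, namely the old ones and $\beta_j\mathcal V_j''$. This gives (1) and (2).

The old modes converge to vectors which extend the previous ones. The new mode is the horizontal unit vector of planet $j$, up to $O(\mu_j)$. By Lemma \ref{lem:pair}(d), the new torsion matrix is
$$\begin{pmatrix}M_{old}+o(1)&O(\mu_j)\\O(\mu_j)&\mu_j(M_{new}+o(1))\end{pmatrix},\qquad M_{new}=\mathrm{const}\cdot\begin{pmatrix}1&4/3\\4/3&-4\end{pmatrix},$$
with a non-zero constant. So (3) holds for small $\mu_j$, and so does (4).
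\end{proof}

\subsection{Verification of Condition \ref{cond}}
Fix the data of Lemma \ref{lem:ring} and let $\eta\to0$. By (1), the function \eqref{eq:Vsym} has a critical point which depends smoothly on $\eta$. By symmetry it is a critical point of $V$ among all configurations. The form $B$ is positive definite by Lemma \ref{lem:pair}(b), because for each planet the terms due to heavy planets dominate.

\subsubsection{The fast system}
Its equations are $\ddot\sigma_i=-3a_i\sum_jm_j\alpha_{ij}(\sigma_i-\sigma_j)$. At $\eta=0$ they are block triangular, with the squared frequencies $0,\omega_0^2,\omega_3^2,\dots,\omega_n^2$. So for small $\eta$ the form $A$ is positive definite and the frequencies are non-resonant.

The mode of frequency near $\omega_0$ has $\sigma_1\ne\sigma_2$ in the limit. The mode of frequency near $\omega_i$ is the $i$-th unit vector, up to $O(\eta)$. By Lemma \ref{lem:pair}(a), the torsion matrix of $\hat A$ has the form
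\begin{equation}\label{eq:block}
\begin{pmatrix}M_h+o(1)&O(\eta)\\O(\eta)&\eta\,(M_l+o(1))\end{pmatrix},
\end{equation}
where $M_h$ is a positive number and $M_l$ is a positive diagonal matrix. It is regular for small $\eta$.

\subsubsection{The slow frequencies}
Before reduction by rotations, the slow system reads $\ddot c=-\mathcal Kc$. The operator $\mathcal K$ is conjugate to the product of the Hessian of $V$ and the positive definite matrix of $B$. It is smooth up to $\eta=0$ and commutes with the symmetry. The slow modes are its eigenvectors with non-zero eigenvalue.

In the odd subspace the vectors $c_i$ of the light planets are vertical. At $\eta=0$ the rows of the heavy planets vanish there, since an odd displacement of the heavy pair is a rotation. The block of the light planets is $\operatorname{diag}(\nu_i^2)$. This gives $n-2$ frequencies $\nu_i+O(\eta)$. Their modes are the vertical unit vectors of the light planets, up to $O(\eta)$.

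In the even subspace we use the momentum conjugate to $X$ and the horizontal components $c_3,\dots,c_n$. By \eqref{eq:Vsym},
$$V_{XX}=\gamma_0\,\mathrm{Id}+2\eta\sum_i\mu_i\gamma_i'\,\xi_i\otimes\xi_i+O(\eta^2),\qquad V_{X\vartheta_i}=2\eta\mu_i\gamma_i\,\xi_i^\perp+O(\eta^2).$$
Moreover $V_{\vartheta\vartheta}=O(\eta^2)$, and the Schur complement of $V_{XX}$ is $\eta^2\mathcal V''+O(\eta^3)$. The contribution of the heavy pair to $B$ is even in $X$. So by Lemma \ref{lem:pair}(b), the matrix of $B$ in the momentum of $X$ is
$$\beta=\beta_0\,\mathrm{Id}+\eta\sum_i\mu_i\bigl(\mathrm{scalar}+\beta_i'\,\xi_i\otimes\xi_i\bigr)+O(\eta^2).$$
With $\mu=\operatorname{diag}(\mu_i)$ and $\beta_l=\operatorname{diag}(\beta_i)+O(\eta)$, we have
$$\mathcal K=\begin{pmatrix}V_{XX}\,\beta&V_{X\vartheta}\,\beta_l\\(\eta\mu)^{-1}V_{\vartheta X}\,\beta&(\eta\mu)^{-1}V_{\vartheta\vartheta}\,\beta_l\end{pmatrix}
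=\begin{pmatrix}\nu_0^2\,\mathrm{Id}+O(\eta)&O(\eta)\\O(1)&O(\eta)\end{pmatrix}.$$
We eliminate one block or the other from the eigenvalue equation.

The small eigenvalues are those of $\eta\,\mu^{-1}\mathcal V''\beta_l+O(\eta^2)$. This gives $n-3$ frequencies which are asymptotic to $\sqrt\eta$ times those of the ring. Their modes tend to the ring modes, and have components $O(\eta)$ on the heavy planets.

The two eigenvalues near $\nu_0^2$ are those of
$$\mathcal K_{11}+\nu_0^{-2}\mathcal K_{12}\mathcal K_{21}+O(\eta^2)=\nu_0^2\,\mathrm{Id}+\eta\Bigl(\mathrm{scalar}+\sum_i\mu_i\Delta_i\,\xi_i\otimes\xi_i\Bigr)+O(\eta^2).$$
By (4) we have $\sum\mu_i\Delta_ie^{2\ii\vartheta_i}\ne0$, so the symmetric matrix in brackets is not scalar. Hence these two frequencies are $\nu_0+O(\eta)$, and their difference has order exactly $\eta$. On the heavy planets their modes tend to $c_1=c_2=e$ and $c_1=c_2=e'$, with $e,e'$ orthonormal and horizontal.

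We have found $2n-3$ positive eigenvalues, and the rotations account for the three others. So the critical point is a non-degenerate minimum modulo rotations.

Suppose that a fixed resonance relation of order at most $4$ holds along a sequence $\eta\to0$. At order $1$, by (2), the coefficients of the $\nu_i$ vanish, and the two frequencies near $\nu_0$ have opposite coefficients. At order $\sqrt\eta$, again by (2), the coefficients of the ring frequencies vanish. At order $\eta$ the last two coefficients vanish. So the slow frequencies are non-resonant for small $\eta$.

\subsubsection{The slow torsion}
Put the two modes near $\nu_0$ first. All the other modes have components $O(\eta)$ on the heavy planets, so the torsion matrix of $\hat B$ again has the form \eqref{eq:block}. By Lemma \ref{lem:pair}(c), the restriction of $\hat B_{12}$ to $c_1=c_2=c$ is a positive multiple of $|c|^4$. So $M_h$ is a positive multiple of
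$$\begin{pmatrix}1&2/3\\2/3&1\end{pmatrix}.$$
The matrix $M_l$ is the torsion matrix of $2\hat B_*$, which is regular by (3). Hence the whole matrix is regular for small $\eta$. This completes the proof of Proposition \ref{prop:adm}. \qed

\end{document}
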